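\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=2.8cm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Sc}{\mathbb S^1}
\newcommand{\Pw}{\mathbb P^{\mathrm{weld}}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathscr P}
\newcommand{\cN}{\mathscr N}
\newcommand{\cL}{\mathcal L}
\newcommand{\bL}{\mathbf L}
\newcommand{\cl}{c_{\mathrm L}}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\WP}{\operatorname{WP}}
\newcommand{\Mob}{\operatorname{M\ddot ob}}
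\newcommand{\Kac}{\operatorname{Kac}}
\newcommand{\Lie}{\operatorname{Lie}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Irreducibility theorem for SLE welding measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $\kappa\in(0,4]$, we prove that the Weil--Petersson group acts
irreducibly on the $L^2$ space of the SLE$_\kappa$ welding, taken modulo
M\"obius maps on one side. This representation belongs to a family of
projective unitary representations indexed by $\lambda\in\C$, in which every
real Virasoro central charge occurs. A member of the family is reducible
exactly when $\lambda$ or $\cl-\lambda$ is the central charge of a minimal
model, where $\cl\ge25$ is the Liouville central charge. We also show that the
M\"obius group acts on functions of mean zero through a multiple of its
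regular representation. It follows that the SLE welding law is strongly
ergodic, and that no measurable change of variables turns composition of
weldings into Gaussian Cameron--Martin shifts.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the unitary representations defined by composing an SLE welding with
deterministic circle homeomorphisms. Our main result is an irreducibility
theorem, together with the exact list of twists for which irreducibility fails.
The list is the set of minimal-model central charges.

\subsection{Background}

A quasi-invariant measure gives a unitary representation: compose with the
transformation and multiply by the square root of its Radon--Nikodym
derivative. For a Gaussian measure and its Cameron--Martin shifts these
operators commute. To obtain the irreducible Schr\"odinger representation, one
must add multiplication operators.

For SLE weldings, the role of the shifts is played by the Weil--Petersson group
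$\WP(\Sc)$. Fan and Sung \cite{FS} proved quasi-invariance for $\kappa<4$, and
Baverez and Jego \cite{BJ25} computed the density for analytic maps. Fan
\cite{Fan} completed the Cameron--Martin theorem for all $\kappa\le4$, showing
that every other homeomorphism gives a singular law. The group of symmetries is
therefore known. We ask how it decomposes the $L^2$ space.

The question belongs to the programme of realizing representations of the
Virasoro algebra by measures on circle homeomorphisms. Kirillov and Yuriev
\cite{KY} realized highest-weight modules in holomorphic polynomials in the
coefficients of a univalent function. Airault and Malliavin \cite{AM} asked for
a measure that makes them unitary. The SLE loop measure \cite{Zhan} has since
been used to construct Virasoro representations with an indefinite invariant
form \cite{BJ24,GQW}, and a representation of central charge $\cl$ was proposed
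in \cite{BJ25}; see also \cite{Cai} for the associated first-order calculus. To
our knowledge, the irreducibility of the whole $L^2$ space has not been
addressed.

Irreducible representations from quasi-invariant measures on \emph{smooth}
diffeomorphisms were obtained by Kosyak \cite{Kos}. Other unitary
representations without a highest weight are described in \cite{Ner}. Our use
of a unique invariant vector follows Olshanski's treatment of spherical
representations \cite{Ols}. The induction in Section~\ref{sec:decay} extends
the moment recursion used for uniqueness in \cite{BJ24}.

\subsection{The stationary law and the irreducibility theorem}

Fix $\kappa\in(0,4]$ and put
\[
 \cl=25+6\Bigl(\frac2{\sqrt\kappa}-\frac{\sqrt\kappa}2\Bigr)^2 .
\]
Let $\Pw$ be the SLE$_\kappa$ welding law of \cite[Definition~1.1]{Fan}. A
sample is $h=g^{-1}\circ f$, where $f$ and $g$ are Riemann maps of the two sides
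of an SLE loop separating $0$ from $\infty$, with $f(0)=0$, $f'(0)=1$ and
$g(\infty)=\infty$. Write $\Mob$ for the M\"obius group of $\D$.

The class of $h$ in $\Mob\backslash\operatorname{Homeo}_+(\Sc)$ is recorded by
the Schwarzian derivative
\[
 S=S_f=\sum_{n\ge2}S_nz^{n-2}.
\]
Let $\cS$ be the compact space of Schwarzians of univalent functions on $\D$.
Right composition $h\mapsto h\circ\varphi$ descends to an action
$S\mapsto S\varphi$. For a Jordan welding, let $A(S)\in(0,\pi]$ be the area of
the bounded domain enclosed by the image of the loop under $w\mapsto1/w$. It
depends only on $S$.

\begin{df}[Stationary law]
Let $\nu$ be the probability measure on $\cS$ obtained by weighting the law of
$S$ under $\Pw$ by $1/A(S)$ and normalizing.
\end{df}

The normalization is possible by Lemma~\ref{lem:fiber}. The measure $\nu$ is
invariant under $\Mob$. It describes the SLE loop as seen from a point that is
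typical for hyperbolic area, and it is the analogue of $\Pw$ on the universal
Teichm\"uller space.

For an analytic circle diffeomorphism $\chi$, Section~\ref{sec:inputs} defines
a bounded function $\Phi_\chi$ on $\cS$, which is the logarithm of a Fredholm
determinant and is holomorphic in the $S_n$. For $\lambda\in\C$ set
$\lambda'=\cl-\lambda$ and
\begin{equation}\label{eq:U}
 U_\lambda(\chi)F(S)=N_\chi
 \exp\Bigl\{-\tfrac12\lambda\Phi_\chi(S)
            -\tfrac12\overline{\lambda'\Phi_\chi(S)}\Bigr\}F(S\chi),
\end{equation}
where the constant $N_\chi>0$ makes the operator unitary on $L^2(\nu)$. At
$\lambda=\cl/2$ the multiplier is the square root of the Radon--Nikodym
derivative. Finally, let
\[
 \Kac=\Bigl\{1-\frac{6(p-q)^2}{pq}:\ p,q\ge2\text{ coprime}\Bigr\}
 \subset(-\infty,1).
\]

\begin{thm}[Irreducibility theorem]\label{thm:main}
Let $\kappa\in(0,4]$ and $\lambda\in\C$. Formula \eqref{eq:U} extends to a
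continuous projective unitary representation $U_\lambda$ of $\WP(\Sc)$ on
$L^2(\nu)$. Its generators satisfy the Virasoro relations with central charge
$2\Re\lambda-\cl$.
\begin{enumerate}[label=(\roman*)]
\item If $\lambda\notin\Kac$ and $\cl-\lambda\notin\Kac$, then $U_\lambda$ is
irreducible.
\item Otherwise $U_\lambda$ is reducible, and the orbit of the constant
function $\one$ spans a proper irreducible subrepresentation.
\item Suppose $\lambda\notin\{0,\cl\}$. Then the equivalence class of
$U_\lambda$ determines $\kappa$ and the set $\{\lambda,\bar\lambda\}$.
Moreover, $U_\lambda$ is not the tensor product of a vacuum representation and
the conjugate of a vacuum representation.
\end{enumerate}
\end{thm}

Since $\cl/2>1$, the untwisted case falls under (i). The quasi-regular
representation of $\WP(\Sc)$ is defined by the quasi-invariance in
\cite[Theorem~1.4]{Fan}, and it agrees with $U_{\cl/2}$ on analytic maps. With
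the bicommutant theorem, this gives the following statement.

\begin{cor}
For every $\kappa\in(0,4]$, the quasi-regular representation of $\WP(\Sc)$ on
$L^2(\nu)$ is irreducible. In particular, multiplication by any bounded
function is a strong limit of linear combinations of its operators.
\end{cor}

At $\lambda=\cl$ we have $\lambda'=0\in\Kac$. The subrepresentation in (ii) is
then the closure of the holomorphic polynomials, which is the space considered
by Airault and Malliavin. It is the simplest of an infinite family of
exceptions.

\subsection{M\"obius correlations and the welding law}

The analytic input to Theorem~\ref{thm:main} is the decay of correlations under
a change of viewpoint.

\begin{thm}\label{thm:tempered}
The representation of $\Mob$ on the functions of mean zero in $L^2(\nu)$ is
contained in a multiple of the regular representation. If $m_1,m_2$ freely
generate a discrete subgroup of $\Mob$, then for all $F\in L^2(\nu)$,
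\begin{equation}\label{eq:kesten}
 (4-2\sqrt3)\operatorname{Var}_\nu(F)
 \le\sum_{i=1}^2\int|F(Sm_i)-F(S)|^2\,\dd\nu(S).
\end{equation}
\end{thm}

This has two consequences for the original welding law.

\begin{cor}\label{cor:strong}
Let $\kappa\in(0,4]$.
\begin{enumerate}[label=(\roman*)]
\item If Borel sets $B_j$ satisfy $\Pw(mB_jm'\,\triangle\,B_j)\to0$ for all
$m,m'\in\Mob$, then $\Pw(B_j)(1-\Pw(B_j))\to0$.
\item Let $\gamma$ be the standard Gaussian measure on $\R^{\mathbb N}$. There
is no Borel map $\Theta$ from weldings to $\R^{\mathbb N}$ such that
$\Theta_*\Pw\ll\gamma$ and, for all $m,m'\in\Mob$,
\[
 \Theta(m\circ h\circ m')-\Theta(h)\in\ell^2\qquad\Pw\text{-a.s.}
\]
\end{enumerate}
\end{cor}

Thus the Cameron--Martin theorem for SLE is not a Gaussian Cameron--Martin
theorem written in other coordinates.

Passing to the quotient by $\Mob$ is necessary in Theorem~\ref{thm:main}. On
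$L^2(\Pw)$ the right action commutes with the left action, so it is reducible.
We do not know whether the two actions together are irreducible on $L^2(\Pw)$.

\subsection{Organization of the proof}

Section~\ref{sec:law} constructs the representations. Section~\ref{sec:poly}
identifies the span of the orbit of $\one$ with a tensor product of two
Virasoro modules, of central charges $\lambda$ and $\lambda'$.
Section~\ref{sec:decay} proves Theorem~\ref{thm:tempered}, which shows that the
constants are the only M\"obius-invariant vectors. Together these give
irreducibility. Reducibility needs a further argument, because a proper
submodule of the polynomials could be dense in $L^2$. In
Section~\ref{sec:irreducible} we turn a singular vector into a differential
operator acting from the other side of the loop, and integrate it by parts.
Section~\ref{sec:welding} returns to $\Pw$. The appendix proves that $\nu$ has
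finite mass.

\section{The stationary law and its representations}\label{sec:law}

We first collect the known formulas for the welding law. We then remove the
exterior marked point, compute the generators of $U_\lambda$, and extend
$U_\lambda$ from analytic maps to $\WP(\Sc)$. Throughout, $\E$ denotes
integration against $\nu$.

\subsection{The law and the inputs}\label{sec:inputs}

Let $M$ be the SLE$_\kappa$ loop measure on the sphere. It is M\"obius
invariant and is carried by Jordan curves \cite{Zhan}. On loops separating $0$
from $\infty$, it is a multiple of $\dd s\otimes\sigma(\dd f)$. Here $e^sf$ is
the inner Riemann map, $f(z)=z+a_2z^2+\cdots$, and $\sigma$ is the law of $f$
under $\Pw$. Put $K=\log|g'(\infty)|$.

\paragraph{The determinant and the density.}
Composition with a quasisymmetric map $\chi$ acts on $\dot H^{1/2}(\Sc)$ by a
symplectic matrix
$\left(\begin{smallmatrix}a_\chi&b_\chi\\ \bar b_\chi&\bar a_\chi
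\end{smallmatrix}\right)$. The block $b_\chi$ is Hilbert--Schmidt exactly when
$\chi\in\WP(\Sc)$ \cite{TT}, and it is trace class when $\chi$ is analytic. The
operator $X_\chi=a_\chi^{-1}b_\chi$ has norm less than one. Let $G_S$ be the
Grunsky operator of $f$. It depends only on $S$, its entries are polynomials in
the $S_n$, and $\|G_S\|\le1$. For analytic $\chi$ define
\[
 \Phi_\chi(S)=\log\det(I+\bar X_\chi G_S),\qquad
 D_\chi(S)=\tfrac12\log\det(I+b_\chi b_\chi^*)+\Re\Phi_\chi(S),
\]
where the logarithm is given by its power series. For $\chi\in\Mob$ both
functions vanish. We use the following two formulas from
\cite[Lemmas~6.10 and~6.11]{Fan}; the second is a form of
\cite[Corollary~1.3]{BJ25}. For analytic $\chi$ and Jordan weldings,
\begin{gather}
 \bar G_{S\chi}=(\bar b_\chi+\bar a_\chi\bar G_S)(a_\chi+b_\chi\bar G_S)^{-1},
 \label{eq:graph}\\
 \int e^{-\cl D_\chi(S)-2K(h\chi)+2K(h)}F(h\chi)\,\dd\Pw(h)=\int F\,\dd\Pw
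 \qquad(F\ge0).\label{eq:density}
\end{gather}

\paragraph{Variations by composition.}
Let $\cP=\C[S_2,S_3,\dots]$. Give $S_n$ level $n$, and let $\cP_N$ be the part
of level $N$. The polynomials $\cP\otimes\bar\cP$ are dense in $L^2(\nu)$ by the
Stone--Weierstrass theorem. By \cite[Lemma~6.7]{Fan}, the circle vector field
\begin{equation}\label{eq:u}
 u(z)=-\epsilon z^{1-n}+\bar\epsilon z^{n+1},\qquad n\ge1,\ \epsilon\in\C,
\end{equation}
acts on polynomials by $\epsilon D_n+\bar\epsilon\bar D_n$, where
$D_n=Y_n+\bar Z_n$. The derivations $Y_n$ and $Z_n$ of $\cP$ raise and lower the
level by $n$, respectively. The derivation $Z_n$ comes from
$f\mapsto z^{n+1}f'$. With the convention $S_k=0$ for $k<2$,
\begin{equation}\label{eq:Z}
 Z_nS_k=(k+n)S_{k-n}+(n^3-n)\delta_{kn}.
\end{equation}
For $n=1,2$, the variation of $f$ is $uf'+\delta_{n2}\,\epsilon/f$ up to an
infinitesimal M\"obius map. Writing $\Lie_uS=uS'+2u'S$, we obtain
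\begin{equation}\label{eq:deltaS}
 \delta S=\Lie_uS+u'''-6\epsilon\,\delta_{n2}\bigl((1/f)'\bigr)^2 .
\end{equation}

Let $v(\theta)=\sum_nv_ne^{in\theta}$ be a real trigonometric polynomial and
$e_t^v$ its flow. Its action on polynomials is the derivation
\[
 A_v=v_0A_0+\sum_{n\ge1}(-i\bar v_nD_n+iv_n\bar D_n),
\]
where $A_0=i(k-l)$ on $\cP_k\otimes\bar\cP_l$. The proofs of
\cite[Lemmas~6.9 and~6.11]{Fan} establish three more facts.
\begin{enumerate}[label=(F\arabic*)]
\item One has
$\frac{\dd}{\dd t}\big|_{t=0}\Phi_{e_t^v}=-\frac i6\sum_{n\ge2}\bar v_nS_n$.
\item There is $\delta(v)>0$ such that, for every polynomial $F$, the function
$t\mapsto F(Se_t^v)$ extends holomorphically to $|t|<\delta(v)$, with a bound
that is uniform in $S$.
\item Every analytic $\chi$ is a uniform limit of finite products $\chi_j$ of
such flows, with $b_{\chi_j}\to b_\chi$ in trace norm.
\end{enumerate}

\subsection{Removing the marked point}

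The welding records the position of $\infty$ in the exterior of the loop. Given
$S$, this position is encoded by $a_2$: the normalized maps with Schwarzian $S$
are $f/(1-qf)$, and their second coefficients are $a_2+q$. The admissible
values of $a_2$ form a domain of area $A(S)$.

\begin{lem}\label{lem:fiber}
The measure $\nu$ is well defined, and $\sigma$ is a multiple of
$\nu(\dd S)\,\dd^2a_2$ restricted to the admissible values of $a_2$. For
analytic $\chi$ and $F\ge0$,
\begin{equation}\label{eq:nu-density}
 \E\bigl[e^{-\cl D_\chi(S)}F(S\chi)\bigr]=\E[F].
\end{equation}
\end{lem}
\begin{proof}
Write the exterior Riemann map of a loop in $\C$ as $\rho g_0+a$, with $\rho>0$
and $g_0(z)=z+O(1/z)$. Lemma~\ref{lem:finite} shows that
$M\{1\le\rho\le2,\ |a|\le1\}<\infty$. Invariance under translations and
dilations, and uniqueness of Haar measure, then give
\[
 M=\rho^{-3}\dd\rho\,\dd^2a\otimes\nu_0(\dd g_0)
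\]
with $\nu_0$ finite. Now apply $w\mapsto1/w$ to a loop separating $0$ from
$\infty$. The new exterior map is $1/(e^sf(1/z))$. Hence $\rho=e^{-s}$ and
$a=-\rho a_2$, while $g_0$ and $S$ determine each other. The factor
$\rho^{-3}\dd\rho\,\dd^2a$ becomes $\dd s\,\dd^2a_2$. This proves the first
assertion, with $\nu$ proportional to $\nu_0$.

In the inverted picture, the marked point has conformal radius $e^{-K}$. Thus
$e^{2K}\dd^2a_2$ is a constant multiple of hyperbolic area on the exterior
domain. Right composition changes the loop by a map that is conformal on that
domain, so it preserves this area. Apply \eqref{eq:density} to the function
$F(S)/A(S)$ and integrate first over the marked point. The result is
\eqref{eq:nu-density}.
\end{proof}

In particular, $\nu$ is invariant under $\Mob$. Differentiating
\eqref{eq:nu-density} and using (F1) gives, for polynomials $F$,
\begin{equation}\label{eq:ibp}
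 \E[D_nF]=\frac{\cl}{12}\E[S_nF],\qquad S_1=0.
\end{equation}

\subsection{Unitary operators and their generators}

Put $N_\chi=\det(I+b_\chi b_\chi^*)^{-\cl/4}$ in \eqref{eq:U}. Since
$\lambda+\lambda'=\cl$, the squared modulus of the multiplier is
$e^{-\cl D_\chi}$. Hence $U_\lambda(\chi)$ is unitary by
\eqref{eq:nu-density}.

Equation \eqref{eq:graph} and block multiplication give
\[
 a_{\chi\omega}+b_{\chi\omega}\bar G_S
 =(a_\omega+b_\omega\bar G_{S\chi})(a_\chi+b_\chi\bar G_S).
\]
The operator $a_{\chi\omega}^{-1}a_\omega a_\chi-I$ is trace class, so we may
take determinants. It follows that the exponential of
\begin{equation}\label{eq:cocycle}
 \Phi_{\chi\omega}(S)-\Phi_\chi(S)-\Phi_\omega(S\chi)
\end{equation}
is independent of $S$. Expression \eqref{eq:cocycle} is continuous along the
path $f(rz)/r$, $0\le r\le1$, so it is itself independent of $S$. Therefore
$U_\lambda$ is a projective representation of the analytic diffeomorphisms. On
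$\Mob$ it is plain composition.

For $c\in\C$, define the operators $C_n^c=\frac c{12}S_n-Y_n$ on $\cP$. On
$\cP\otimes\bar\cP$ put
\begin{equation}\label{eq:L}
 \bL_{-n}=C_n^\lambda-\bar Z_n,\qquad
 \bL_n=Z_n-\overline{C_n^{\lambda'}}\quad(n\ge1),\qquad \bL_0=-iA_0 .
\end{equation}

\begin{lem}\label{lem:generator}
Let $\bL_v=\sum_nv_n\bL_n$. Up to a phase, $U_\lambda(e_t^v)$ is a
one-parameter unitary group $Q_t$. For every polynomial $F$ and
$|t|<\delta(v)$,
\[
 Q_tF=\sum_{j\ge0}\frac{(it)^j}{j!}\bL_v^jF,
\]
with uniform convergence.
\end{lem}
\begin{proof}
Let $\beta=\frac i{12}\sum_{n\ge2}
\bigl(\lambda\bar v_nS_n-\overline{\lambda'}v_n\bar S_n\bigr)$. By (F1), this
polynomial is the derivative of the multiplier at $t=0$, and
$A_v+\beta=i\bL_v$. Since \eqref{eq:cocycle} is constant, $U_\lambda(e_t^v)$ is
a scalar multiple of
\[
 Q_tF(S)=\exp\Bigl\{\int_0^t\beta(Se_s^v)\,\dd s\Bigr\}F(Se_t^v).
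\]
We have $2\Re\beta=-\cl\,\frac{\dd}{\dd t}\big|_{t=0}D_{e_t^v}$, so
\eqref{eq:ibp} shows that $Q_t$ is unitary. By (F2), $Q_tF$ is holomorphic for
$|t|<\delta(v)$ and is bounded uniformly in $S$. The group law identifies its
Taylor coefficients.
\end{proof}

\subsection{Extension to the Weil--Petersson group}

We say that $\varphi_j\to\varphi$ in $\WP(\Sc)$ if the convergence is uniform
and $b_{\varphi_j}\to b_\varphi$ in Hilbert--Schmidt norm. In that case
$a_{\varphi_j}\to a_\varphi$ weakly. The symplectic identities upgrade this to
strong convergence of $a_{\varphi_j}$ and of its adjoint. The block formulas
for products and inverses then show that $\WP(\Sc)$ is a metrizable topological
group.

The radial cutoffs in the proof of \cite[Lemma~6.16]{Fan} approximate any
$\varphi\in\WP(\Sc)$ uniformly by analytic maps, with Hilbert--Schmidt
convergence of the Grunsky operators $b\bar a^{-1}$. Thus analytic maps are
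dense. By (F3), finite products of the flows $e_t^v$ are dense as well.

\begin{prop}\label{prop:extension}
$U_\lambda$ extends to a continuous projective unitary representation of
$\WP(\Sc)$.
\end{prop}
\begin{proof}
The projective unitary group of $L^2(\nu)$ is a Polish group. A continuous
homomorphism from a dense subgroup into a Polish group extends to the whole
group. It therefore suffices to show that $U_\lambda(\chi_j)\to I$ strongly
when analytic maps $\chi_j$ tend to the identity.

Fix $S$, and let $S^w$ be the Schwarzian of $f(wz)/w$. The function
$w\mapsto\Phi_{\chi_j}(S^w)$ is holomorphic on $\D$, continuous on $\bar\D$,
and zero at $w=0$. Since $\nu$ is rotation invariant, $\E[\Phi_{\chi_j}]=0$.
Put $x_j=\cl\Re\Phi_{\chi_j}$. By \eqref{eq:nu-density},
\[
 \E[e^{-x_j}-1+x_j]=\det(I+b_{\chi_j}b_{\chi_j}^*)^{\cl/2}-1\longrightarrow0 .
\]
The integrand is at least a constant times $\min(x_j^2,|x_j|)$, so
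$\E|x_j|\to0$. Apply Kolmogorov's weak-type inequality for conjugate functions
on the circle $|w|=1$, and integrate over $S$. This gives
\[
 \nu\{|\Im\Phi_{\chi_j}|>\eta\}\le C\eta^{-1}\E|\Re\Phi_{\chi_j}|
 \longrightarrow0\qquad(\eta>0).
\]
The multipliers in \eqref{eq:U} thus tend to $1$ in probability. They have norm
one, so they tend to $1$ in $L^2(\nu)$.

By \eqref{eq:graph}, $G_{S\chi_j}\to G_S$ entrywise, and hence $S\chi_j\to S$.
Consequently $U_\lambda(\chi_j)F\to F$ for continuous $F$, and then for every
$F\in L^2(\nu)$.
\end{proof}

\section{Polynomial vectors and the Kac table}\label{sec:poly}

Here we find the closed span of the orbit of $\one$. The calculation is
algebraic, because the generators \eqref{eq:L} are sums of two commuting
Virasoro actions.

We use two classical results. First, let $L_n=Z_n$ and $L_{-n}=C_n^c$ for
$n\ge1$, and let $L_0$ be the level. These operators on $\cP$ satisfy
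\[
 [L_m,L_n]=(m-n)L_{m+n}+\frac c{12}(m^3-m)\delta_{m+n,0};
\]
this is the Kirillov--Yuriev module of weight zero \cite{KY,AM}. It follows
that the $\bL_n$ satisfy the same relations with central charge
$\lambda-\overline{\lambda'}=2\Re\lambda-\cl$.

Second, let $V_c$ be the vacuum module. It is the Verma module of weight zero
divided by the submodule generated by $L_{-1}$ applied to the highest-weight
vector. It is reducible exactly when $c\in\Kac$ \cite{FF,Wang}.

Let $\cN_c\subset\cP$ be the submodule generated by $1$, and let
$\varepsilon(F)$ be the constant term of $F$.

\begin{lem}\label{lem:kac}
The functionals $F\mapsto\varepsilon(Z_{n_1}\cdots Z_{n_k}F)$ span the graded
dual of $\cP$. Moreover, $\cN_c=\cP$ if and only if $c\notin\Kac$.
\end{lem}
\begin{proof}
Suppose $F$ is not constant, and let $S_n$ be the variable of largest index
occurring in $F$. By \eqref{eq:Z},
$Z_nF=(n^3-n)\,\partial F/\partial S_n\ne0$. By iteration, every nonzero
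homogeneous polynomial is sent to a nonzero constant by some word in the $Z_n$.
This is the first assertion.

The contragredient module of $\cP$ is therefore generated by $\varepsilon$.
This vector has highest weight zero, and $L_{-1}\varepsilon=0$ because
$\cP_1=0$. So the contragredient module is a quotient of $V_c$. At level $N$,
both have dimension equal to the number of partitions of $N$ into parts of size
at least two. Hence they are isomorphic. The annihilator of $\cN_c$ in $V_c$ is
the radical of the Shapovalov form, which vanishes exactly when $V_c$ is
irreducible.
\end{proof}

\begin{prop}\label{prop:cyclic}
The closed span $\mathcal H_\lambda$ of
$\{U_\lambda(\varphi)\one:\varphi\in\WP(\Sc)\}$ is the closure of
$\cN_\lambda\otimes\overline{\cN_{\lambda'}}$ in $L^2(\nu)$.
\end{prop}
\begin{proof}
The space $\cN_\lambda\otimes\overline{\cN_{\lambda'}}$ contains $\one$ and is
stable under every $\bL_n$. By Lemma~\ref{lem:generator}, its closure is stable
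under $U_\lambda(e_t^v)$ for small $t$, and hence for all $t$. By density and
Proposition~\ref{prop:extension}, it is stable under $\WP(\Sc)$. So it contains
$\mathcal H_\lambda$.

Conversely, if a polynomial belongs to $\mathcal H_\lambda$, then so do its
images under all the $\bL_n$, again by Lemma~\ref{lem:generator}. Equation
\eqref{eq:L} gives
\[
 (C_n^\lambda F_1)\bar F_2=\bL_{-n}(F_1\bar F_2)+F_1\overline{Z_nF_2},\qquad
 F_1\overline{C_n^{\lambda'}F_2}=-\bL_n(F_1\bar F_2)+(Z_nF_1)\bar F_2 .
\]
Every element of $\cN_c$ of positive level is a sum of terms $C_n^cF$ with
$F\in\cN_c$. Induction on the total level now puts
$\cN_\lambda\otimes\overline{\cN_{\lambda'}}$ inside $\mathcal H_\lambda$.
\end{proof}

\section{Decay of M\"obius correlations}\label{sec:decay}

We prove Theorem~\ref{thm:tempered} by showing that correlations of polynomials
are integrable over $\Mob$. Near a boundary point, a smooth circle vector field
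is almost an infinitesimal M\"obius map, and the area theorem controls the
error. Integration by parts then lowers the level of one polynomial until it is
constant.

For $m\in\Mob$ we have $Sm=(S\circ m)(m')^2$. For a function $G$ on $\cS$,
write $G_m(S)=G(Sm)$. For a vector field $w$ in the Lie algebra of $\Mob$,
write $A_w$ for its action on functions. When $z_0=m(0)$ satisfies
$|z_0|\ge9/10$, put
\[
 e(m,S)=(1-|z_0|)^2\bigl(1+|(1/f)'(z_0)|^2\bigr),\qquad
 \bar e(m)=\E[e(m,S)].
\]
The function $(1/f)'$ depends only on $S$. By the area theorem, its square has
uniformly bounded integral over $\{9/10<|z|<1\}$. Haar measure on $\Mob$ is the
product of $(1-|z_0|^2)^{-2}\dd^2z_0$ and an angle measure. Therefore
\begin{equation}\label{eq:integrable}
 \int_{\{|m(0)|\ge9/10\}}\bar e(m)\,\dd m<\infty .
\end{equation}

\begin{lem}[Variation at a distant point]\label{lem:far}
Let $n\in\{1,2\}$ and $|\epsilon|\le1$. For every $m$ with $|m(0)|\ge9/10$,
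there are a real number $\alpha$ and a M\"obius vector field $w$, both bounded
uniformly in $m$, such that for every polynomial $G$,
\[
 (\epsilon D_n+\bar\epsilon\bar D_n)G_m
 =\alpha A_0G_m+(A_wG)_m+O\bigl(e(m,S)\bigr).
\]
The implied constant depends only on $G$.
\end{lem}
\begin{proof}
Let $\zeta=z_0/|z_0|$, and let $u$ be as in \eqref{eq:u}. Since $u$ is tangent
to the circle, its Taylor polynomial of degree two at $\zeta$ is a M\"obius
vector field. We can therefore write
\[
 u(z)=i\alpha z+u_1(z)+u_2(z).
\]
Here $\alpha$ is real and bounded, $u_1$ is a bounded M\"obius vector field
with $u_1(\zeta)=0$, and $u_2(z)=O(|z-\zeta|^3)$.

On $\{|z|\le1/2\}$, both $|m'(z)|$ and $|m(z)-\zeta|$ are comparable to
$1-|z_0|$. Thus the pullback $w=(u_1\circ m)/m'$ is a bounded M\"obius vector
field, and the pullback of $u_2$ is $O((1-|z_0|)^2)$ on this disc.

Now pull back \eqref{eq:deltaS} by $m$. The terms $i\alpha z$ and $u_1$ produce
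$\alpha A_0G_m$ and $(A_wG)_m$. The function $Sm$ is bounded on compact sets by
Nehari's inequality. So $u_2$ changes each of its Taylor coefficients by
$O((1-|z_0|)^2)$. The pullback of $u'''$ as a quadratic differential has the
same order. By Koebe's distortion theorem, the pullback of $((1/f)')^2$ is
$O(e(m,S))$ on $\{|z|\le1/2\}$. Finally, $G_m$ is a polynomial in finitely many
Taylor coefficients of $Sm$ and their conjugates, and these are bounded.
\end{proof}

\begin{prop}\label{prop:decay}
For polynomials $H,G$ with $\E[G]=0$,
\[
 |\E[HG_m]|\le C_{H,G}\,\bar e(m)\qquad(|m(0)|\ge9/10).
\]
\end{prop}
\begin{proof}
We use induction on the total level of $H$, for all $G$ at once. When $H$ is
constant, the left side vanishes by M\"obius invariance.

Otherwise we may take $H=H_1\bar H_2$ with homogeneous $H_1,H_2\in\cP$. After
complex conjugation, we may assume that $H_1$ has positive level. We have
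$\cl\notin\Kac$, and $L_{-1},L_{-2}$ generate all the negative modes. By
Lemma~\ref{lem:kac}, it is therefore enough to treat $H_1=C_n^{\cl}F$ with
$n\in\{1,2\}$.

Put $\tilde H=F\bar H_2$. Then
\[
 H=\Bigl(\frac{\cl}{12}S_n-D_n\Bigr)\tilde H+F\,\overline{Z_nH_2}.
\]
The last term has lower level, so the induction hypothesis covers it. Identity
\eqref{eq:ibp} applies to $\tilde HG_m$. Indeed, the Taylor coefficients of $S$
at $z_0$ are series in the $S_k$, and these series and their variations
converge uniformly. We obtain
\[
 \E\Bigl[G_m\Bigl(\frac{\cl}{12}S_n-D_n\Bigr)\tilde H\Bigr]
 =\E[\tilde H\,D_nG_m].
\]
The operator $D_n$ is a linear combination of the operators in
Lemma~\ref{lem:far} with $\epsilon=1$ and $\epsilon=i$. Up to an error
$O(\bar e(m))$, the right side is thus a combination, with bounded
coefficients, of
\[
 \E[\tilde H\,A_0G_m]=-\E[(A_0\tilde H)G_m]
 \qquad\text{and}\qquad\E[\tilde H\,(A_wG)_m],
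\]
where $w$ runs over a fixed basis of the Lie algebra. Both $\tilde H$ and
$A_0\tilde H$ have lower level than $H$. Each $A_wG$ is a polynomial of mean
zero. The induction hypothesis completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tempered}]
Polynomials of mean zero are dense in the orthogonal complement of $\one$.
Their matrix coefficients are bounded, and they are integrable over $\Mob$ by
Proposition~\ref{prop:decay} and \eqref{eq:integrable}. Hence they are square
integrable. A unitary representation with a dense set of vectors whose matrix
coefficients are square integrable is contained in a multiple of the regular
representation \cite{Rie}.

The same containment then holds for the restriction to a discrete subgroup. In
the regular representation of the free group on $m_1,m_2$, the operator
$m_1+m_1^{-1}+m_2+m_2^{-1}$ has norm $2\sqrt3$ \cite{Kes}. Expanding the right
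side of \eqref{eq:kesten} gives the inequality.
\end{proof}

\section{Irreducibility and its exceptions}\label{sec:irreducible}

The preceding two sections give irreducibility of $\mathcal H_\lambda$ at once.
We then show that $\mathcal H_\lambda$ is a proper subspace on the Kac table,
and separate the representations by three moments of the vector $\one$.

\subsection{The cyclic subspace}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
The extension and the central charge were obtained in
Proposition~\ref{prop:extension} and Section~\ref{sec:poly}. Let $T$ be a
bounded operator on $\mathcal H_\lambda$ that commutes with $U_\lambda$. Then
$T\one$ is M\"obius invariant, so it is constant by
Theorem~\ref{thm:tempered}. Since $\one$ is cyclic in $\mathcal H_\lambda$, the
operator $T$ is scalar. Thus $\mathcal H_\lambda$ is irreducible for every
$\lambda$.

If $\lambda,\lambda'\notin\Kac$, then Lemma~\ref{lem:kac} and
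Proposition~\ref{prop:cyclic} give $\mathcal H_\lambda=L^2(\nu)$.
\end{proof}

\subsection{Singular vectors from the other side of the loop}

For $n\ge1$, let $\cL_n$ be the $(1,0)$ part of the derivative along the
deformation of the loop by the vector field $w^{n+1}\partial_w$. On the inner
map it acts by $\cL_nf=f^{n+1}$. It is therefore a derivation of
$\C[a_2,a_3,\dots]$ that lowers the level by $n$, where $a_k$ has level $k-1$.
It annihilates the conjugate coefficients.

Normalize $g$ by $g'(\infty)=e^K$. Let $\mathscr T$ consist of the finite sums
of functions $\zeta(K)R$, where $\zeta\in C_c^\infty(\R)$ and $R$ is a
polynomial in the coefficients of $f$ and $g$ and in their conjugates. These
functions are bounded, and they are supported on uniformly bounded loops. The
space $\mathscr T$ is stable under $\cL_n$ by the variational formula for the
exterior map under polynomial vector fields \cite{BJ24,GQW}.

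Conformal restriction and its first variation
\cite[Lemma~2.2 and Proposition~3.1]{GQW} show that $M$ is quasi-invariant
under the flow of $w^{n+1}\partial_w$, on loops in a fixed disc and for small
times. The logarithmic derivative is given by a Laurent coefficient at $\infty$
of the Schwarzian of $g^{-1}$. The flow preserves the inner conformal radius,
so the formula passes to $\sigma$. Thus there is a polynomial $\theta_n$ in
$e^{-K}$ and the coefficients of $g$ such that
\begin{equation}\label{eq:outer}
 \int\cL_n\psi\,\dd\sigma=\int\theta_n\psi\,\dd\sigma
 \qquad(\psi\in\mathscr T).
\end{equation}

\begin{prop}\label{prop:proper}
If $c\in\Kac$, then $\cN_c\otimes\bar\cP$ is not dense in $L^2(\nu)$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:kac}, we can choose a level $N$, a polynomial $F_0\in\cP_N$,
and an operator $\Xi=\sum_{\mathbf n}\xi_{\mathbf n}Z_{n_1}\cdots Z_{n_k}$,
with $n_1+\dots+n_k=N$ in each term, such that
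\[
 \Xi F_0=1,\qquad \varepsilon(\Xi F)=0\quad(F\in\cN_c).
\]
Reverse each word and replace $Z$ by $\cL$:
\[
 \hat\Xi=\sum_{\mathbf n}\xi_{\mathbf n}\cL_{n_k}\cdots\cL_{n_1}.
\]

Regard polynomials as functions on the group of formal series
$z+a_2z^2+\cdots$ under composition. The $Z_n$ generate right translations, and
the $\cL_n$ generate left translations. Set $F^f(\omega)=F(\omega\circ f)$.
Differentiating $F(\omega_1\circ\dots\circ\omega_k\circ f)$ once in each
$\omega_i$ at the identity gives
\[
 (\hat\Xi F)(f)=\varepsilon(\Xi F^f).
\]
On polynomials of bounded level, right translation by $f$ is the exponential of
a linear combination of the nilpotent operators $Z_n$. So $F\in\cN_c$ implies
$F^f\in\cN_c$, and $\hat\Xi$ vanishes on $\cN_c$. Since the $\cL_n$ annihilate
conjugate coefficients, $\hat\Xi$ vanishes on $\cN_c\otimes\bar\cP$. On the
other hand, $\hat\Xi F_0$ has level zero, and its value at the identity is $1$.
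Hence $\hat\Xi F_0=1$.

Choose $\psi=\zeta(K)\in\mathscr T$ with $\int\psi\,\dd\sigma=1$, and define
\[
 \ell(F)=\int(\hat\Xi F)\,\psi\,\dd\sigma\qquad(F\in\cP\otimes\bar\cP).
\]
By \eqref{eq:outer}, each $\cL_n$ can be moved onto the test function, where it
becomes $\theta_n-\cL_n$. This operator preserves $\mathscr T$. Therefore
$\ell(F)=\int F\tilde\psi\,\dd\sigma$ for some bounded $\tilde\psi$. The law of
$S$ under $\sigma$ is a multiple of $A\nu$, and $A\le\pi$. So $\ell$ is
continuous for the norm of $L^2(\nu)$. It vanishes on $\cN_c\otimes\bar\cP$,
and $\ell(F_0)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
If $\lambda\in\Kac$, then Propositions~\ref{prop:cyclic} and~\ref{prop:proper}
show that $\mathcal H_\lambda\ne L^2(\nu)$. If $\lambda'\in\Kac$, use the
complex conjugate of Proposition~\ref{prop:proper}. We have already proved that
$\mathcal H_\lambda$ is irreducible.
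\end{proof}

\subsection{Inequivalence}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
An equivalence of projective representations carries the M\"obius-invariant
line to the M\"obius-invariant line, because $\Mob$ has no nontrivial
characters. It intertwines the generators up to additive constants. These
constants are fixed by $\langle\bL_n\one,\one\rangle=0$. Hence the norm of any
polynomial in the $\bL_n$ applied to $\one$ is an invariant.

For $F,G\in\cP$, identity \eqref{eq:ibp} applied to $F\bar G$ gives
\begin{equation}\label{eq:adjoint}
 \langle C_n^{\cl}F,G\rangle=\langle F,Z_nG\rangle .
\end{equation}
Taking $n=2$, $F=1$ and $G=S_2$, we find $\|S_2\|^2=72/\cl$. Thus
\[
 x:=2\|\bL_{-2}\one\|^2=\frac{|\lambda|^2}{\cl},\qquad
 y:=2\|\bL_2\one\|^2=\frac{|\lambda'|^2}{\cl}.
\]

Next put $\Lambda=L_{-2}^2-\frac35L_{-4}$ and $\mathsf n(c)=c(5c+22)/10$. In the
module $\cP$ of central charge $c$, the Virasoro relations give
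\[
 L_1\Lambda1=0,\qquad L_4\Lambda1=0,\qquad L_2^2\Lambda1=\mathsf n(c).
\]
By \eqref{eq:Z}, the kernel of $Z_1$ in $\cP_4$ is spanned by $S_2^2$, and
$Z_2^2S_2^2=72$. Therefore $\Lambda1=\mathsf n(c)S_2^2/72$. For $c=\cl$, this
vector has squared norm $\mathsf n(\cl)$, by \eqref{eq:adjoint}. On $\cP$ the
operator $\bL_{-n}$ acts as $C_n^\lambda$. It follows that
\begin{equation}\label{eq:fourth}
 \bigl\|(\bL_{-2}^2-\tfrac35\bL_{-4})\one\bigr\|^2
 =\frac{|\mathsf n(\lambda)|^2}{\mathsf n(\cl)}
 =\mathsf n(x)-\frac{11xy}{5\cl+22}.
\end{equation}
The second equality uses $(5x+22)(5\cl+22)-|5\lambda+22|^2=110y$.

If $\lambda\notin\{0,\cl\}$, then $xy>0$. So the three invariants determine
$\cl$, and hence $\kappa$. They then determine $|\lambda|$ and
$|\cl-\lambda|$, and hence $\{\lambda,\bar\lambda\}$.

In the tensor product of a vacuum representation and a conjugate vacuum
representation, the negative modes act on the invariant vector through the
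first factor only. That factor must have central charge $x$. The left side of
\eqref{eq:fourth} would then equal $\mathsf n(x)$, which is impossible when
$xy>0$.
\end{proof}

\section{Consequences for the welding law}\label{sec:welding}

We deduce Corollary~\ref{cor:strong}. Almost invariance on the left reduces a
set to the quotient by $\Mob$, and the spectral gap on the right does the rest.

\begin{proof}[Proof of Corollary~\ref{cor:strong}]
Choose a Borel section of $h\mapsto S$, and write $h=(m,S)$ with $m\in\Mob$.
The left action is multiplication in the first coordinate. By
Lemma~\ref{lem:fiber}, $\Pw$ is equivalent to $\eta\otimes\nu$, where $\eta$ is
any probability measure equivalent to Haar measure. Convergence in measure is
the same for equivalent probability measures.

For (i), left almost invariance and dominated convergence give
\[
 \one_{B_j}(m_1m_2,S)-\one_{B_j}(m_2,S)\longrightarrow0
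\]
in $\eta\otimes\eta\otimes\nu$-measure. The map $(m_1,m_2)\mapsto(m_1m_2,m_2)$
preserves the measure class. So, by Fubini's theorem, there are sets
$B_j'\subset\cS$ with $\Pw(B_j\,\triangle\,\{S\in B_j'\})\to0$. Right almost
invariance then gives $\nu(B_j'm\,\triangle\,B_j')\to0$ for every $m\in\Mob$.
Inequality \eqref{eq:kesten} yields $\nu(B_j')(1-\nu(B_j'))\to0$, which proves
(i).

For (ii), suppose that $\Theta=(\Theta_j)$ exists, and put
$B_j=\{\Theta_j>0\}$. The density of $\Theta_*\Pw$ can be approximated in
$L^1(\gamma)$ by functions of finitely many coordinates. Hence $\Theta_j$
converges in law to a standard Gaussian, and $\Pw(B_j)\to1/2$. For fixed $m$
and $m'$, the difference $\Theta_j(m\circ h\circ m')-\Theta_j(h)$ tends to zero
almost surely. The limiting Gaussian has no atom at zero, so the sets $B_j$ are
almost invariant. This contradicts (i).
\end{proof}

\section{Appendix}

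The appendix proves the finiteness statement used in Lemma~\ref{lem:fiber}. The
point is that a long loop cannot have very small natural length.

\subsection{The mass of loops of a given size}

Let $d=1+\kappa/8$, and let $\mathfrak m_\eta$ be the $d$-dimensional Minkowski
content measure of a curve $\eta$. We use the following results.
\begin{enumerate}[label=(\alph*)]
\item \cite[Theorems~4.1 and~4.2]{Zhan} The rooted loop measures $\mu_z$ are
translates of one another. They satisfy
\begin{align*}
 M(\dd\eta)\,\mathfrak m_\eta(\dd z)&=\mu_z(\dd\eta)\,\dd^2z,\\
 \mu_0(\dd\eta)\,\mathfrak m_\eta(\dd w)
 &=|w|^{2(d-2)}\,\mathbb P_{0,w}(\dd\eta)\,\dd^2w .
\end{align*}
Here $\mathbb P_{0,w}$ is the two-sided whole-plane SLE law, whose first arm is
a whole-plane SLE$_\kappa(2)$ from $0$ to $w$. Under $\mu_0$, after an exit
time, the rest of the loop is a chordal SLE$_\kappa$ back to $0$.
\item \cite{LR} For chordal SLE$_\kappa$ in a domain $\Omega$, the expected
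content has density $G_\Omega$, the SLE Green function. For
$r\le\operatorname{dist}(z,\partial\Omega)/2$, the curve hits $B(z,r)$ with
probability at most $Cr^{2-d}G_\Omega(z)$.
\item \cite{HY} For whole-plane SLE$_\kappa(2)$ from $0$ to $\infty$, the
content accumulated before leaving a fixed disc about $0$ is less than $t$ with
probability at most $C\exp(-t^{-1/(d-1)}/C)$.
\end{enumerate}

\begin{lem}\label{lem:finite}
The set of loops contained in $B(0,5)$ with diameter at least $2$ has finite
$M$-measure. This set contains $\{1\le\rho\le2,\ |a|\le1\}$.
\end{lem}
\begin{proof}
The inclusion follows from Koebe's estimates. For a loop rooted at $0$, let $X$
be the content accumulated up to the exit time $\tau$ of $B(0,1/4)$. Let $E$ be
the event that the loop reaches the unit circle. A loop of diameter at least
$2$ travels a distance $1$ from any of its points. By the first identity in
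(a), the mass in question is at most
\[
 25\pi\int_EX^{-1}\,\dd\mu_0 .
\]

Condition on the loop up to time $\tau$. Its complement $\Omega$ contains
$\{|w|>1/4\}$. Cover the unit circle by finitely many discs of radius $1/8$
centered on it. On each disc, $G_\Omega$ varies by a bounded factor, by the
Koebe and Harnack inequalities. So (b) bounds the conditional probability of
$E$ by a constant times the conditional expectation of $\mathfrak m_\eta(R)$,
where $R=\{1/2\le|w|\le2\}$. The second identity in (a) now gives
\[
 \int_EX^{-1}\,\dd\mu_0
 \le C\int X^{-1}\mathfrak m_\eta(R)\,\dd\mu_0
 =C\int_R|w|^{2(d-2)}\,\E_{0,w}[X^{-1}]\,\dd^2w .
\]
For $w\in R$, the map $z\mapsto wz/(w-z)$ sends the first arm to a whole-plane
SLE$_\kappa(2)$ from $0$ to $\infty$. On $B(0,1/4)$ its derivative has modulus
between $4/9$ and $4$, and the image of this disc contains $B(0,1/6)$. By
conformal covariance of the content and (c), $\E_{0,w}[X^{-1}]$ is bounded
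uniformly for $w\in R$.
\end{proof}

\end{document}
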